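# A short proof of conformal welding for Gaussian multiplicative chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kupiainen, McAuley and Saksman proved that two discs can be conformally welded along two independent Gaussian multiplicative chaos measures with sufficiently small parameters. We give a short proof, based on one estimate for a single measure and a pigeonhole argument. The proof does not use independence. It gives existence and uniqueness for all rotations when $\gamma_1^2+\gamma_2^2<2$, and for almost every rotation in the whole subcritical range $\gamma_1,\gamma_2<\sqrt2$.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$. We identify functions and measures on $\mathbb T$ with periodic ones on $\mathbb R$, and write $|\cdot|$ for Lebesgue measure. A *circle map* is an increasing homeomorphism $\psi$ of $\mathbb R$ with $\psi(x+1)=\psi(x)+1$.

A *welding* of two circle maps $(\psi_1,\psi_2)$ is a pair of conformal maps $f_1,f_2$, from $\mathbb D$ and $\hat{\mathbb C}\setminus\overline{\mathbb D}$ onto the two sides of a Jordan curve $\Gamma$, whose homeomorphic extensions to the boundary satisfy
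$$f_j(e^{2\pi ix})=F(\psi_j(x)),\qquad j=1,2,$$
for one homeomorphism $F:\mathbb T\to\Gamma$. With $\phi_j(e^{2\pi ix})=e^{2\pi i\psi_j(x)}$, this says $f_1\circ\phi_1^{-1}=f_2\circ\phi_2^{-1}$. The welding is *normalised* if $f_2(z)=z+O(1/z)$ at infinity.

We use the same construction of the chaos measure as [AJKS, KMS]. Let $W$ be white noise on $\mathbb T\times(0,\infty)$ with intensity $y^{-2}dx\,dy$. Put $w(y)=\frac2\pi\arctan\frac{\pi y}2\le y$ and
$$H_\varepsilon(x)=W\big(\{(x',y):y\ge\varepsilon,\ \operatorname{dist}(x',x)\le w(y)/2\}\big).$$
As $\varepsilon\to0$, the covariance tends to $\log(2/|\sin\pi(x-x')|)$. The limit field is the trace of the Gaussian free field on the circle plus an independent Gaussian constant. For $0\le\gamma<\sqrt2$ let
$$\tau(dx)=\lim_{\varepsilon\to0}e^{\gamma H_\varepsilon(x)-\frac{\gamma^2}2\operatorname{Var}H_\varepsilon(x)}\,dx,\qquad \psi(x)=\frac{\tau([0,x])}{\tau([0,1])}\quad(0\le x\le1).$$
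Almost surely $\psi$ extends to a circle map, which we call a *$\gamma$-chaos map*.

**Theorem 1.** *For $j=1,2$ let $\psi_j$ be a $\gamma_j$-chaos map, with $\gamma_j\in[0,\sqrt2)$. Their joint law is arbitrary.*

1. *If $\gamma_1^2+\gamma_2^2<2$, then almost surely the following holds for every $\theta\in\mathbb R$. The pair $(\psi_1+\theta,\psi_2)$ has a normalised welding whose maps are Hölder continuous up to $\partial\mathbb D$, and every other welding is obtained from it by post-composition with a Möbius map. Moreover $F$ depends continuously on $\theta$ in the uniform norm.*
2. *For all $\gamma_1,\gamma_2<\sqrt2$, almost surely the same existence, Hölder continuity and uniqueness hold for Lebesgue-almost every $\theta$.*

The main theorem of Kupiainen, McAuley and Saksman [KMS, Theorem 1.2] asserts existence and uniqueness for $(\psi_1+\Theta_1,\psi_2+\Theta_2)$. There the $\psi_j$ are independent, $\gamma_1=\gamma_2\le\gamma_0$ for an unspecified $\gamma_0>0$, and the $\Theta_j$ are arbitrary random variables. Part 1 with $\theta=\Theta_1-\Theta_2$ gives this for any $\gamma_0<1$. It also gives their extensions to unequal parameters and to continuity in the rotation [KMS, Theorems 6.1 and 6.2].

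**Other previous results.** Astala, Jones, Kupiainen and Saksman [AJKS] welded one chaos measure to Lebesgue measure for all $\gamma<\sqrt2$. This is the case $\gamma_2=0$ of part 1. Binder and Kojar [BK] extended their method to two independent measures with parameters below about $0.18$.

For independent measures with *equal* subcritical parameters and an independent uniform rotation, the welding curve is an SLE-type loop. This follows from Sheffield's quantum zipper [She] through [AHS] and [FS]. A simplified approach to the zipper is given in [PS]. That route identifies the curve, but it relies on SLE theory and does not treat unequal parameters or all rotations at once.

**What is new.** The main contribution is the proof. In [KMS], half-annuli are chosen at Euclidean scales on each side, and their sizes in chaos length must then be matched. The matching uses an oscillating random walk and large deviation bounds for several families of events.

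We index scales by chaos length, which is common to both sides. Roughly speaking, side $j$ spoils at most a fraction $\gamma_j^2/2$ of these scales. If the two fractions add up to less than one, many scales are good for both sides, and nothing has to be matched. One explicit test function then gives the Hölder bound. We use no Beltrami equation, quasiconformal extension or SLE, and no lemma of [KMS] or [AJKS].

To my knowledge, the range in part 1, the removal of independence, and part 2 for unequal parameters are also new. We make no claim about a prescribed rotation when $\gamma_1^2+\gamma_2^2\ge2$.

**Borrowed ideas.** The scheme of approximating, bounding moduli and applying the Jones–Smirnov theorem comes from [AJKS], which builds on work of Lehto. The splitting into coarse and fine fields is also used there. Bounding moduli by $H^{1/2}$ energies of the non-inverted maps is an idea of [KMS]. Lin and Rohde [LR] use a related many-good-scales criterion to weld dendrites.

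## 2. Reduction to two propositions

Let $\psi$ be a circle map, $Q=\psi^{-1}$ and $K\ge1$. Call an interval $I$ *$K$-good* for $\psi$ if
$$\frac{|Q(J)|}{|Q(I)|}\ge\frac1K\Big(\frac{|J|}{|I|}\Big)^K\qquad\text{for all intervals }J\subset I.$$
Put $I(u,t)=[u-e^{-t},u+e^{-t}]$, and measure the bad scales at $u$ by
$$b_\psi(u,N)=\big|\{t\in[0,N]:I(u,t)\text{ is not $K$-good for }\psi\}\big|.$$
This is $1$-periodic in $u$ and non-increasing in $K$. Also $b_{\psi+\theta}(u,N)=b_\psi(u-\theta,N)$.

Call $\psi$ *Hölder* if $\psi(x+h)-\psi(x)\le Ch^a$ for some $a>0$, all $x$ and all $h\in[0,1]$. Equivalently, $|Q(J)|\ge c|J|^{1/a}$ for all intervals with $|J|\le1$.

**Proposition 2 (a welding criterion).** *Let $\psi_1,\psi_2$ be Hölder circle maps. Suppose that for some $K$, $C_0$, $\eta>0$ and $q>1+\eta$,*
$$\int_0^1e^{q(b_{\psi_1}(u,N)+b_{\psi_2}(u,N))}\,du\le C_0e^{\eta N}\qquad\text{for all }N\in\mathbb N.\tag{1}$$
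*Then $(\psi_1,\psi_2)$ has a normalised welding that is Hölder continuous up to $\partial\mathbb D$. The welding is unique up to Möbius maps.*

**Proposition 3 (few bad scales).** *Let $\psi$ be a $\gamma$-chaos map, $1<q<2/\gamma^2$ (with $2/0=\infty$) and $\eta>0$. There is a $K$ such that, almost surely, $\psi$ is Hölder and*
$$\sup_{N\in\mathbb N}\ e^{-\eta N}\int_0^1e^{q\,b_\psi(u,N)}\,du<\infty.$$

**Proof of Theorem 1.** For part 1, choose $q_j<2/\gamma_j^2$ with $1/q:=1/q_1+1/q_2<1$, and let $\eta=(q-1)/4$. Apply Proposition 3 to $\psi_j$ with exponent $q_j$, and take the larger $K$. Hölder's inequality gives (1) for $(\psi_1+\theta,\psi_2)$, with constants independent of $\theta$. Now apply Proposition 2. Continuity in $\theta$ is checked at the end of Section 3.

For part 2, choose $1<q<\min_j2/\gamma_j^2$ and $\eta=(q-1)/4$. By Fubini and Proposition 3, almost surely
$$\int_0^1\sum_Ne^{-3\eta N}\int_0^1e^{q(b_{\psi_1}(u-\theta,N)+b_{\psi_2}(u,N))}\,du\,d\theta\le C\sum_Ne^{-\eta N}<\infty.$$
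So for almost every $\theta$, (1) holds with $3\eta<q-1$ in place of $\eta$. ∎

## 3. Proof of the welding criterion

We use four standard facts.

**(C1) Analytic welding.** If $\psi_1,\psi_2$ are real-analytic diffeomorphisms, the uniformisation theorem gives a normalised welding with $\Gamma$ analytic. By Koebe's theorem, every normalised welding has $|F|\le2$.

**(C2) Douglas' formula** [A, Ch. 2]. The harmonic extension of a continuous $g:\mathbb T\to\mathbb R$ to either side of the unit circle has Dirichlet integral
$$D(g)=\frac1{2\pi}\int_0^1\!\!\int_{\mathbb R}\frac{(g(x)-g(y))^2}{(x-y)^2}\,dy\,dx.$$

**(C3) Teichmüller's theorem** [A, Ch. 4]. A ring domain separating $\{z_1,z_1'\}$ from $\{z_2,z_2'\}$ has modulus at most
$$\Lambda\Big(\frac{|z_1-z_2|\,|z_1'-z_2'|}{|z_1-z_1'|\,|z_2-z_2'|}\Big).$$
Here $\Lambda$ is increasing, $\Lambda(0+)=0$ and $\Lambda(R)\le\frac1{2\pi}\log(16(R+1))$.

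**(C4) Removability** [JS, Corollary 2]. If the Riemann map onto the inside of a Jordan curve $\Gamma$ is Hölder on $\overline{\mathbb D}$, then every homeomorphism of $\hat{\mathbb C}$ that is conformal off $\Gamma$ is Möbius.

The first lemma builds a function of height $|G|$ and energy $O(|G|)$ from a set $G$ of good scales.

**Lemma 4.** *Let $G\subset[1,\infty)$ be bounded and measurable, and suppose $I(u,t)$ is $K$-good for $\psi$ for all $t\in G$. Then the continuous function*
$$g(v)=|\{t\in G:v\in I(u,t)+\mathbb Z\}|$$
*satisfies $D(g\circ\psi)\le C_K|G|$.*

*Proof.* Constants depend only on $K$. Let $E_t=Q(I(u,t))$ and $\ell_t=|E_t|<1$. Take $s\in G$ and $t>s$, and put $\sigma=|G\cap[s,t]|\le t-s$. By goodness, the two components of $E_s\setminus E_t$ have lengths
$$p_\pm\ge c(1-e^{s-t})^K\ell_s\ge c(1-e^{-\sigma})^K\ell_s.$$
The first inequality also shows that $\log(\ell_r/\ell_{r+1})\ge c'>0$ for every $r\in G$. Since $\ell$ is decreasing, for $t\ge s+1$ we get
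$$\log\frac{\ell_s}{\ell_t}\ge\int_s^{t-1}\log\frac{\ell_r}{\ell_{r+1}}\,dr\ge c'(\sigma-1).$$
For $t<s+1$ the resulting bound is trivial. Hence
$$\int_{E_t}\int_{\mathbb R\setminus E_s}\frac{dy\,dx}{(x-y)^2}=\sum_\pm\log\Big(1+\frac{\ell_t}{p_\pm}\Big)\le\kappa(\sigma):=2\log\Big(1+\frac{Ce^{-c'\sigma}}{(1-e^{-\sigma})^K}\Big).$$
The function $\kappa$ is integrable on $(0,\infty)$.

Write $g\circ\psi=\int_G\chi_t\,dt$, where $\chi_t$ is the indicator of $E_t+\mathbb Z$. For $s<t$, the product $(\chi_s(x)-\chi_s(y))(\chi_t(x)-\chi_t(y))$ equals $1$ if one of $x,y$ is in $E_t+\mathbb Z$ and the other is outside $E_s+\mathbb Z$. Otherwise it is $0$. Expanding the square in (C2) gives
$$D(g\circ\psi)\le\frac2\pi\int_G\int_{G\cap(s,\infty)}\kappa(|G\cap[s,t]|)\,dt\,ds\le\frac2\pi|G|\int_0^\infty\kappa(\sigma)\,d\sigma.\qquad∎$$

**Lemma 5.** *Consider a normalised welding of $(\psi_1,\psi_2)$ with $\Gamma$ analytic. Let $A,B\subset\mathbb T$ be disjoint closed arcs of positive length. Let $g:\mathbb T\to\mathbb R$ be continuous, with $g=1$ on $A$ and $g=0$ on $B$. Then*
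$$\frac1{D(g\circ\psi_1)+D(g\circ\psi_2)}\le\Lambda\Big(\frac{16\operatorname{dist}(F(A),F(B))}{\operatorname{diam}F(A)\,\operatorname{diam}F(B)}\Big),\tag{2}$$
$$\operatorname{diam}F(B)\ge4^{-1/|\psi_2^{-1}(B)|}.\tag{3}$$

*Proof.* Transport the harmonic extension of $g\circ\psi_j$ by $f_j$. The two functions agree on the analytic curve $\Gamma$. Together they form a continuous function on the sphere, equal to $1$ on $F(A)$ and $0$ on $F(B)$, with Dirichlet integral $D(g\circ\psi_1)+D(g\circ\psi_2)$. By Dirichlet's principle, the left side of (2) is at most the modulus of the ring $\hat{\mathbb C}\setminus(F(A)\cup F(B))$.

Apply (C3) with $z_1\in F(A)$ and $z_2\in F(B)$ realising the distance. Choose $z_j'$ in the same arc as $z_j$, at least half that arc's diameter away. Since $|z_1'-z_2'|\le4$, we obtain (2).

For $z_0\in F(B)$, the function $(f_2(z)-z_0)/z$ is holomorphic outside $\overline{\mathbb D}$ and equals $1$ at infinity. By subharmonicity,
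$$0\le\int_0^1\log|F(\psi_2(x))-z_0|\,dx\le|\psi_2^{-1}(B)|\log\operatorname{diam}F(B)+\log4.$$
This is (3). ∎

**Proof of Proposition 2.**

*Step 1: smoothing.* Let $Q_j=\psi_j^{-1}$ and $Q_j^n(u)=\mathbb E\,Q_j(u+\xi/n)$, where $\xi$ is a standard normal variable. Then $\psi_j^n=(Q_j^n)^{-1}$ is a circle map and a real-analytic diffeomorphism. We have $Q_j^n\to Q_j$ and $\psi_j^n\to\psi_j$ uniformly. The bound $|Q_j(J)|\ge c|J|^{1/a}$ survives averaging, so the $\psi_j^n$ are uniformly Hölder.

Let $f_1^n,f_2^n,F^n$ be the normalised weldings given by (C1). By (3), $\operatorname{diam}F^n(B)$ has a positive lower bound that depends on the arc $B$ only through $|B|$, and not on $n$.

Goodness also survives. Fix $N$, and suppose that $I=I(u,t)$ is $K$-good for $\psi_j$, with $t\in[0,N]$. Let $I'=I(u,t+1)$, so that $I'+s\subset I$ for $|s|\le e^{-N-1}$. For $n\ge n_0(N)$, with $n_0$ independent of $u$ and $t$, we have $Q_j^n(I')\subset Q_j(I)$ and $\mathbb P(|\xi/n|\le e^{-N-1})\ge\frac12$. Then for every interval $J\subset I'$,
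$$|Q_j^n(J)|=\mathbb E|Q_j(J+\xi/n)|\ge\frac1{2K}\Big(\frac{|J|}{e|I'|}\Big)^K|Q_j^n(I')|.$$
So $I'$ is $K'$-good for $\psi_j^n$, where $K'=2Ke^K$.

*Step 2: equicontinuity.* Let $A$ be a closed interval of length $e^{-N-1}$. By (1), some $u\in A$ satisfies
$$q\,(b_{\psi_1}(u,N)+b_{\psi_2}(u,N))\le(1+\eta)N+1+\log C_0.$$
Since $q>1+\eta$, there are $\delta>0$ and $N_0$, independent of $A$, such that for $N\ge N_0$ the scales $t\in[0,N]$ that are good at $u$ for *both* maps have measure at least $\delta N$.

Let $G\subset[1,N+1]$ be this set of scales shifted by $1$, and let $g$ be as in Lemma 4. Then $g/|G|$ equals $1$ on $A$. It vanishes on the closed arc $B$ complementary to $I(u,1)$, which has length $1-2/e$. For $n\ge n_0(N)$, Step 1 and Lemma 4 give
$$D\big((g/|G|)\circ\psi_j^n\big)\le C/N,\qquad j=1,2.$$
So (2) gives $cN\le\Lambda(C/\operatorname{diam}F^n(A))$. The upper bound on $\Lambda$ now yields, with new constants,
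$$\operatorname{diam}F^n(A)\le Ce^{-cN}\qquad\big(|A|=e^{-N-1},\ N\ge N_0,\ n\ge n_0(N)\big).\tag{4}$$

*Step 3: separation.* Let $u\ne v$ in $\mathbb T$. Choose disjoint closed arcs $A\ni u$ and $B\ni v$, and a Lipschitz $g$ as in Lemma 5. Every circle map satisfies $\int_0^1(\psi(x+h)-\psi(x))\,dx=h$. By (C2) and the uniform Hölder bound,
$$D(g\circ\psi_j^n)\le C+C\int_0^1\!\!\int_0^1\frac{(\psi_j^n(x+h)-\psi_j^n(x))^2}{h^2}\,dx\,dh\le C+C\int_0^1h^{a-1}dh.$$
Since $\Lambda(0+)=0$, (2) and (3) give
$$\inf_n|F^n(u)-F^n(v)|\ge c(u,v)>0.\tag{5}$$

*Step 4: the limit.* The $F^n$ are uniformly bounded and, by (4), equicontinuous. Along a subsequence they converge uniformly to some $F$. It is Hölder by (4) and injective by (5). Let $\Gamma=F(\mathbb T)$.

The boundary values $F^n\circ\psi_j^n$ converge uniformly to $F\circ\psi_j$. By the maximum principle, $f_1^n$ and $f_2^n(z)-z$ converge uniformly on their closed discs. The limit maps $f_1,f_2$ are non-constant, hence univalent by Hurwitz's theorem. Each image is a domain with boundary $\Gamma$, so it is a component of $\hat{\mathbb C}\setminus\Gamma$. The first image is bounded and the second contains $\infty$. Thus $(f_1,f_2)$ is a normalised welding.

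The boundary values of $f_j$ are Hölder, so $f_j$ is Hölder up to $\partial\mathbb D$ by the Hardy–Littlewood theorem. If $(\tilde f_1,\tilde f_2)$ is another welding, the maps $\tilde f_j\circ f_j^{-1}$ agree on $\Gamma$. They form a homeomorphism of the sphere that is conformal off $\Gamma$, and it is Möbius by (C4). ∎

**Continuity in $\theta$.** In part 1 of Theorem 1, the constants in (4) and (5) do not depend on $\theta$. So the limits $F_\theta$ are uniformly Hölder and satisfy (5) uniformly. If $\theta_n\to\theta$, Step 4 shows that every subsequence of $F_{\theta_n}$ has a further subsequence converging to a normalised welding of $(\psi_1+\theta,\psi_2)$. By uniqueness, the limit is $F_\theta$.

## 4. Proof that there are few bad scales

Fix $1<q<p<2/\gamma^2$ and put $\zeta=p-\gamma^2p(p-1)/2$. Then $\zeta-1=(p-1)(1-\gamma^2p/2)>0$. Fix $0<a<(\zeta-1)/p$.

We use four standard facts.

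**(G1) Moments** [RV, §2]. Let $\nu$ be the $\gamma$-chaos on a compact interval of a stationary field with covariance $\log^+(1/|x-y|)$ plus a continuous function. For subintervals $J$ of positive length, $\mathbb E\,\nu(J)^p\le C|J|^\zeta$, and $\nu(J)$ has all negative moments.

**(G2) Kahane's inequality** [RV, Theorem 2.1]. Increasing the covariance pointwise increases $\mathbb E\,\nu(J)^s$ when $s>1$ or $s<0$.

**(G3) Peyrière's rooted measure formula** (see [Sha]). For measurable $\Phi\ge0$,
$$\mathbb E\int_0^1\Phi(x,\tau)\,\tau(dx)=\int_0^1\mathbb E\,\Phi(x,\rho_x\tau)\,dx,\qquad\rho_x(y)=\Big(\frac2{|\sin\pi(x-y)|}\Big)^{\gamma^2}.$$

**(G4) Gaussian suprema** [BLM, Chs. 5 and 13]. If $S$ is the supremum of a bounded separable centred Gaussian process with variances at most $v$, then $\mathbb Ee^{\lambda S}\le e^{\lambda\mathbb ES+\lambda^2v/2}$. A continuous centred Gaussian process on $[0,1]$ with $\mathbb E(X_s-X_t)^2\le C|s-t|$ has expected oscillation bounded in terms of $C$.

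Suppose a random measure on an interval of length at most $1$ satisfies $\mathbb E\,\nu(J)^p\le C|J|^\zeta$. Each subinterval $J$ is covered by at most two dyadic subintervals of length at most $2|J|$. Therefore
$$\mathbb E\sup_J\Big(\frac{\nu(J)}{|J|^a}\Big)^p\le C'\sum_{i\ge0}2^{i(1+ap-\zeta)}<\infty.\tag{6}$$
Applying this to $\tau$ on each half of the circle shows that $\psi$ is almost surely Hölder with exponent $a$.

Let $0<\alpha\le a$. For $x\in\mathbb R$ and $k\ge2$ put
$$B_k=[x-2^{-k},x+2^{-k}],\qquad A_k^\pm=x\pm[2^{-k-1},2^{-k}].$$
For a measure $\nu$ define
$$M_k(\nu)=\max_\pm\sup_{J\subset A_k^\pm}\frac{\nu(J)}{(2^k|J|)^\alpha},\qquad m_k(\nu)=\min_\pm\nu(A_k^\pm),$$
where $J$ ranges over intervals. The only random quantities we need to control are the ratios
$$Z_k(x)=\frac{M_k(\tau)}{m_{k+2}(\tau)}.$$
Call a finite set $T\subset\{2,3,\dots\}$ *sparse* if it contains no two consecutive integers. The empty set is sparse.

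The next lemma is pathwise. It uses only that $\psi$ is a circle map with Hölder exponent $a$.

**Lemma 6.** *For each $L\ge1$ there is a deterministic $K=K(\alpha,L)$ such that, for all $x$ and $N$,*
$$b_\psi(\psi(x),N)\le C_*+\frac\alpha aN+\max_T\sum_{k\in T}\log\frac{Z_k(x)}L.$$
*The maximum is over sparse $T\subset\{2,\dots,n\}$, where $n=\lceil N/(a\log2)\rceil$. The finite constant $C_*$ may depend on $\psi$, but not on $x$ or $N$.*

*Proof.* Let $\mu=\tau/\tau([0,1])$, $M_k=M_k(\mu)$, $m_k=m_k(\mu)$ and $u=\psi(x)$. Then $Z_k=M_k/m_{k+2}$. Define
$$R_k=\sup_{j\ge k}2^{\alpha(j-k)}M_j,\qquad\text{so that}\qquad R_k=\max(M_k,2^\alpha R_{k+1}).$$
The Hölder bound gives $R_k\le C_*2^{-ak}$. Also $R_2\ge m_2\ge1/C_*$, uniformly in $x$. Call a radius $r$ *good* if $[u-r,u+r]$ is $K$-good.

*Claim: for a suitable $K=K(\alpha,L)$, every $r$ with $R_k/L\le r\le m_k$ is good.*

Cut an interval $J\subset B_k$ into the pieces $J\cap A_j^\pm$, $j\ge k$. All but at most two of the non-trivial pieces are whole intervals $A_j^\pm$, whose lengths decrease geometrically on each side of $x$. Hence
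$$\mu(J)\le R_k\sum_{j,\pm}(2^k|J\cap A_j^\pm|)^\alpha\le C_\alpha R_k(2^k|J|)^\alpha.$$
Let $I=[u-r,u+r]$. Since $r\le m_k$, we have $Q(I)\subset B_k$, and so $2^k\le2/|Q(I)|$. For an interval $J\subset I$ it follows that
$$\frac{|J|}{|I|}=\frac{\mu(Q(J))}{2r}\le C_\alpha L\Big(\frac{|Q(J)|}{|Q(I)|}\Big)^\alpha.$$
This proves the claim with $K=\max(1/\alpha,(C_\alpha L)^{1/\alpha})$.

Now walk through the integers, starting at $k=2$ and stopping once $k>n$. Step to $k'=k+2$ if $R_k=M_k$, and to $k'=k+1$ otherwise. To each step attach the range of radii $[R_{k'}/L,R_k/L]$. We measure sets of radii by $dr/r$.

- For a step of length one, $R_k=2^\alpha R_{k+1}$. The whole range has measure $\alpha\log2$.
- For a step of length two, the claim at index $k+2$ shows that the bad radii in the range satisfy $m_{k+2}<r\le M_k/L$. They have measure at most $\log^+(Z_k/L)$.

By the two bounds on $R_k$, these ranges cover $[e^{-N},1]$ except for a set of measure at most $C_*$. Steps of length one contribute at most $n\alpha\log2\le\alpha N/a+1$. The starting points of the steps of length two with $Z_k>L$ form a sparse set. ∎

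**Lemma 7.** *There is a constant $C_1$ such that, for every sparse $T$,*
$$\mathbb E\int_0^1\prod_{k\in T}Z_k(x)^q\,\tau(dx)\le C_1^{\#T}.$$

*Proof.* The density $\rho_x$ in (G3) decreases with the distance from $x$, so replacing $\tau$ by $\rho_x\tau$ can only decrease $Z_k(x)$. It therefore suffices to prove $\mathbb E\prod_{k\in T}Z_k(x)^q\le C_1^{\#T}$ for fixed $x$.

Let $\tau^\varepsilon$ be the chaos built from the white noise below height $\varepsilon$, so that $\tau=e^{\gamma H_\varepsilon-\frac{\gamma^2}2\operatorname{Var}H_\varepsilon}\,\tau^\varepsilon$. Put $\varepsilon_k=2^{-k-4}$. Then
$$Z_k\le e^{\gamma O_k}X_kY_k,\quad\text{where}\quad O_k=\operatorname*{osc}_{B_k}H_{\varepsilon_k},\quad X_k=M_k(2^k\tau^{\varepsilon_k}),\quad Y_k=\frac1{m_{k+2}(2^k\tau^{\varepsilon_k})}.$$
Define $s>0$ by $1/q=1/p+2/s$. By Hölder's inequality, it suffices to bound each of
$$\mathbb E\prod_{k\in T}X_k^p,\qquad\mathbb E\prod_{k\in T}Y_k^s,\qquad\mathbb E\exp\Big(s\gamma\sum_{k\in T}O_k\Big)\tag{7}$$
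by $C^{\#T}$.

*Fine fields.* Let $\delta<\varepsilon\le1/64$ and $0\le d\le8$. The covariance of $H_\delta-H_\varepsilon$ at distance $\varepsilon d$ is
$$\int_\delta^\varepsilon(w(y)-\varepsilon d)^+\frac{dy}{y^2}\le\int_{\delta/\varepsilon}^1(y-d)^+\frac{dy}{y^2}.$$
The right side is the standard truncation of the covariance $\log^+(1/d)-(1-d)^+$ on $\mathbb R$, which does not depend on $\varepsilon$. Let $\nu$ be the chaos with this covariance. By (G2), for $|J|\le8$ the moments of $\varepsilon^{-1}\tau^\varepsilon(\varepsilon J)$ of orders $p$ and $-s$ are at most those of $\nu(J)$. Since $\alpha\le a$, (G1) and (6) give $\mathbb EX_k^p\le C$ and $\mathbb EY_k^s\le C$, uniformly in $k$ and $x$.

The restriction of $\tau^\varepsilon$ to an interval depends only on the white noise above the $\varepsilon/2$-neighbourhood of that interval. So $X_k$ depends only on the noise at horizontal distance in $2^{-k-5}[15,33]$ from $x$. For $Y_k$ the corresponding range is $2^{-k-5}[3,9]$. In both ranges the ratio of the endpoints is less than $4$. As $T$ is sparse, the variables $(X_k)_{k\in T}$ are independent, and so are the variables $(Y_k)_{k\in T}$. This bounds the first two terms in (7).

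*Coarse fields.* From the definition,
$$\mathbb E(H_\varepsilon(y)-H_\varepsilon(z))^2\le2|y-z|/\varepsilon.$$
Since $|B_k|=32\varepsilon_k$, (G4) gives $\mathbb EO_k\le C$. The sum $\sum_{k\in T}O_k$ is the supremum, over all choices of $y_k,z_k\in B_k$, of the Gaussian variable $\sum_{k\in T}\xi_k$, where $\xi_k=H_{\varepsilon_k}(y_k)-H_{\varepsilon_k}(z_k)$.

For $k\le l$, the field $H_{\varepsilon_l}-H_{\varepsilon_k}$ is independent of $H_{\varepsilon_k}$. By Cauchy–Schwarz,
$$|\mathbb E\,\xi_k\xi_l|=\big|\mathbb E\,\xi_k\,(H_{\varepsilon_k}(y_l)-H_{\varepsilon_k}(z_l))\big|\le64\cdot2^{-(l-k)/2}.$$
Thus $\operatorname{Var}\sum_{k\in T}\xi_k\le C\,\#T$, and (G4) bounds the third term in (7). ∎

**Proof of Proposition 3.** Choose $\alpha\in(0,a]$ with $q\alpha/a\le\eta/2$. With $n$ as in Lemma 6, put
$$S_N=\sum_{\substack{T\subset\{2,\dots,n\}\\T\text{ sparse}}}L^{-q\,\#T}\int_0^1\prod_{k\in T}Z_k(x)^q\,\tau(dx).$$
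The constant $C_1$ in Lemma 7 does not depend on $L$. So we can fix $L$ large enough that
$$\mathbb ES_N\le(1+C_1L^{-q})^n\le Ce^{\eta N/4}\qquad\text{for all }N.$$
Then $\sum_Ne^{-\eta N/2}S_N$ has finite mean, and hence $\sup_Ne^{-\eta N/2}S_N<\infty$ almost surely.

Take $K=K(\alpha,L)$. The substitution $u=\psi(x)$ and Lemma 6 give
$$\int_0^1e^{q\,b_\psi(u,N)}\,du=\frac1{\tau([0,1])}\int_0^1e^{q\,b_\psi(\psi(x),N)}\,\tau(dx)\le\frac{e^{qC_*}}{\tau([0,1])}\,e^{\eta N/2}S_N.$$
The right side is almost surely $O(e^{\eta N})$. This proves Proposition 3 and completes the proof of Theorem 1. ∎
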